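\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\QMod}{\mathsf{QMod}}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\T}{\mathsf T}
\newcommand{\pt}{\mathsf p}
\newcommand{\od}{\mathsf o}
\newcommand{\eu}{\mathsf e}
\newcommand{\ft}{\mathrm{ft}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\wt}{\mathrm{wt}}
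\newcommand{\SL}{\mathrm{SL}_2(\mathbb Z)}

\begin{document}

\setcounter{section}{-1}

\title[Elliptic curves and rational equivalence]{Gromov-Witten theory of elliptic curves\\ modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gromov-Witten cycles of an elliptic curve $E$ in the rational Chow ring of $\Mbar_{g,n}\times E^n$ are the Fourier coefficients of a quasimodular form and satisfy the holomorphic anomaly equation. The result answers a question of Oberdieck and Pixton and holds for every smooth family of elliptic curves. As a consequence, the quasimodularity of the simple Hurwitz numbers of $E$ lifts to the Chow group of $0$-cycles on the moduli space of curves. The proof is by localization on a family of cubic surfaces which degenerates to the cone over $E$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
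\tableofcontents

\section{Introduction}

\subsection{Elliptic curves}
Let $B$ be a nonsingular complex variety, and let
$$\pi:\cE\to B$$
be a smooth family of elliptic curves. The case of a single elliptic curve $E$, where $B$ is a point, is the main example. We denote the $n$-fold fiber product over $B$ by $\cE^n$ and the class of the zero section by\footnote{Chow groups have $\QQ$-coefficients throughout.} $\pt\in\CH^1(\cE)$.

Let $\Mbar_{g,n}(\pi,d)$ be the moduli space of degree $d$ stable maps from connected curves to the fibers of $\pi$. We always assume $2g-2+n>0$. The domain of a map and the images of the markings define a proper morphism
$$\ft\times\ev:\Mbar_{g,n}(\pi,d)\to\Mbar_{g,n}\times\cE^n\,.$$
The virtual class has dimension $2g-2+n$ over $B$. The {\em Gromov-Witten cycles} of $\pi$ are the coefficients of the series
$$\sC_{g,n}=\sum_{d=0}^\infty q^d\,(\ft\times\ev)_*[\Mbar_{g,n}(\pi,d)]^{\vir}\ \in\ \CH^{g-1+n}(\Mbar_{g,n}\times\cE^n)[[q]]\,.$$

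\subsection{Quasimodularity in cohomology}
Let $E_k(q)=1+O(q)$ be the Eisenstein series of weight $k$, and let $C_2=-E_2/24$. The algebra of quasimodular forms,
$$\QMod=\QQ[C_2,E_4,E_6]=\bigoplus_{k\geq0}\QMod_k\,,$$
is graded by weight. By the results of Dijkgraaf \cite{D} and Kaneko-Zagier \cite{KZ}, the series which counts simply branched genus $g\geq 2$ covers of $E$ lies in $\QMod_{6g-6}$. Okounkov and Pandharipande \cite{OkP1,OkP2} proved quasimodularity for all descendent invariants of $E$. The following stronger result is proven in \cite[Theorems 2 and 3]{OP}.

\vspace{8pt}
\noindent{\bf Theorem A} (Oberdieck-Pixton). {\em For an elliptic curve $E$, the cohomology class of $\sC_{g,n}$ lies in $H^*(\Mbar_{g,n}\times E^n)\otimes\QMod$ and satisfies a holomorphic anomaly equation.}

\subsection{The Chow question}
A cycle $\alpha\in\CH^*(E^n)$ determines a series
$$\sC_g(\alpha)=\sum_{d=0}^\infty q^d\,\ft_*\big(\ev^*\alpha\cap[\Mbar_{g,n}(E,d)]^{\vir}\big)\ \in\ \CH^*(\Mbar_{g,n})[[q]]\,.$$
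Oberdieck and Pixton \cite[Section 0.7, Comment 3]{OP} asked whether
\begin{equation}\label{question}
\sC_g(\alpha)\ \stackrel{?}{\in}\ \CH^*(\Mbar_{g,n})\otimes\QMod
\end{equation}
holds for every $\alpha$.

Already for a point $\alpha=(y_1,\ldots,y_n)$, the question is not cohomological. If $g=1$ and the $y_i$ are distinct, the coefficient of $q$ is the class of the moduli point $[E,y_1,\ldots,y_n]$. Such classes span an infinite dimensional space for $n\geq 11$, while cohomology records only their degrees. See \cite{PS} for a study of $0$-cycles on $\Mbar_{g,n}$.

Theorem A is proven by degenerating $E$ to a nodal curve. To preserve rational equivalence, the degeneration should have a rational base and should carry sections through the $y_i$. As observed in \cite{OP}, the argument would then require elliptic curves of arbitrarily large rank over a complex rational function field.

Oberdieck \cite{O} has recently conjectured quasimodularity and a holomorphic anomaly equation in Chow for the universal abelian variety of every dimension. In dimension $1$, his insertions are defined over the whole moduli space of elliptic curves, and he expects the degeneration method to apply to them. Modularity results for Noether-Lefschetz and $d$-elliptic cycles have been obtained in cohomology by analytic methods \cite{GGI}.

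\subsection{Quasimodularity in Chow}\label{insertions}
To specify weights, we use the Chow-K\"unneth decomposition of $\cE$. Let $\rho_i$ be the projection of $\Mbar_{g,n}\times\cE^n$ which omits the $i^{th}$ factor $\cE$, and let $\pt_i$ be the class $\pt$ on that factor. For a cycle $\Omega$, we define three {\em insertions} at the marking $i$:
\begin{align*}
1&:\quad \Omega\mapsto\rho_i^*\rho_{i*}\Omega\,, & \wt(1)&=0\,,\\
\od&:\quad \Omega\mapsto\Omega-\pt_i\cdot\rho_i^*\rho_{i*}\Omega-\rho_i^*\rho_{i*}(\pt_i\cdot\Omega)\,, & \wt(\od)&=1\,,\\
\pt&:\quad \Omega\mapsto\rho_i^*\rho_{i*}(\pt_i\cdot\Omega)\,, & \wt(\pt)&=2\,.
\end{align*}
The insertion $\od$ is the projector to the odd part of the motive of $\cE$. After an insertion of $1$ or $\pt$, the corresponding factor $\cE$ may be dropped. We write $\Omega(\gamma_1,\ldots,\gamma_n)$ for the result of inserting $\gamma_i$ at every marking $i$. No information is lost:
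\begin{equation}\label{recover}
\Omega=\sum_{\gamma\in\{1,\od,\pt\}^n}\Omega(\gamma_1,\ldots,\gamma_n)\cdot\prod_{\gamma_i=1}\pt_i\,.
\end{equation}

Our first result answers question \eqref{question}.

\begin{thm}\label{main}
For every smooth family $\pi$ of elliptic curves,
$$\sC_{g,n}\ \in\ \CH^{g-1+n}(\Mbar_{g,n}\times\cE^n)\otimes\QMod\,.$$
For $\gamma_i\in\{1,\od,\pt\}$, the series $\sC_{g,n}(\gamma_1,\ldots,\gamma_n)$ has weight $2g-2+\sum_i\wt(\gamma_i)$.
\end{thm}

In particular, the Gromov-Witten cycles of all degrees span a finite dimensional subspace of the Chow group.

The second result determines the dependence on $C_2$. Let
$$\iota:\Mbar_{g-1,n+2}\to\Mbar_{g,n}\,,\qquad j:\Mbar_{g_1,|S_1|+1}\times\Mbar_{g_2,|S_2|+1}\to\Mbar_{g,n}$$
be the gluing morphisms.

\begin{thm}\label{hae}
For $\gamma=(\gamma_1,\ldots,\gamma_n)\in\{1,\od,\pt\}^n$, the following equation holds in $\CH^*(\Mbar_{g,n}\times\cE^n)\otimes\QMod$:
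\begin{eqnarray*}
\frac{d}{dC_2}\sC_{g,n}(\gamma)&=&\iota_*\sC_{g-1,n+2}(\gamma,1,1)\\
&&+\sum_{\substack{g_1+g_2=g\\ S_1\sqcup S_2=\{1,\ldots,n\}}}j_*\Big(\sC_{g_1,|S_1|+1}(\gamma_{S_1},1)\cdot\sC_{g_2,|S_2|+1}(\gamma_{S_2},1)\Big)\\
&&-\ 2\sum_{\gamma_i=\pt}\psi_i\cdot\sC_{g,n}(\gamma_1,\ldots,\gamma_{i-1},1,\gamma_{i+1},\ldots,\gamma_n)\,.
\end{eqnarray*}
The first sum is over ordered stable splittings.
\end{thm}

For the Weierstrass family, Theorems \ref{main} and \ref{hae} give the dimension $1$ case of the two main conjectures of \cite{O}.

\subsection{Hurwitz cycles}
Let $g\geq2$, and let $y=(y_1,\ldots,y_{2g-2})$ be distinct points of $E$. Define
$$\mathsf{Hur}_{g,d}(y)=\sum_{f:C\to E}\frac{1}{|\Aut(f)|}\,[C,x_1,\ldots,x_{2g-2}]\ \in\ \CH_0(\Mbar_{g,2g-2})\,.$$
The sum is over connected degree $d$ covers which have a simple ramification point $x_i$ over each $y_i$ and no other ramification. The degree of $\mathsf{Hur}_{g,d}(y)$ is the Hurwitz number studied in \cite{D,KZ}.

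\begin{thm}\label{hur}
For every $E$ and every $y$, we have
$$\sum_{d=1}^\infty\mathsf{Hur}_{g,d}(y)\,q^d\ \in\ \CH_0(\Mbar_{g,2g-2})\otimes\bigoplus_{k=4g-4}^{6g-6}\QMod_k\,.$$
\end{thm}

\subsection{Proof strategy}
We do not deform $E$. If $F=0$ is a cubic equation for $E$, the threefold
$$Z=\{F(X_0,X_1,X_2)=uV^3\}\ \subset\ \PP^3\times\Aff^1$$
carries a $\mathbb C^*$-action whose fixed locus consists of $E$ and one point. The Gromov-Witten cycles of $Z$ vanish in high degree for dimension reasons. Virtual localization turns the vanishing into relations in Chow among the cycles of $E$. Since every invariant rational curve passes through the isolated fixed point, the relations can be written without a K\"unneth decomposition of the diagonal of $E$. Modular forms enter through the genus $0$ mirror theorem for cubic surfaces.

The general method comes from the study of the quintic threefold. Fan and Lee \cite{FL} obtain recursions for a hypersurface by localization on an auxiliary space. Chang, Guo, and Li \cite{CGL} derive the polynomial structure for the quintic from a graph sum with quintic and point vertices together with a degree bound. The graph sum goes back to Givental \cite{G01}, and anomaly equations are derived by differentiating such sums in \cite{LP}. Our contribution is to carry out these steps for $Z$ with cycles on $\Mbar_{g,n}\times\cE^n$. Theorem A is not used.

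The smoothness of $\pi$ is essential for the argument. Lian's conjecture \cite{Lian} on the $d$-elliptic loci in $\Mbar_g$ involves nodal targets and is not addressed here.

\section{The cone over an elliptic curve}

\subsection{Overview}
We construct the threefold $Z$ over the base $B$ and prove that its Gromov-Witten series are polynomials.

\subsection{Weierstrass form}
The discriminant trivializes the $12^{th}$ power of the Hodge line bundle of $\pi$. Pull-back to the associated $\mathbb C^*$-torsor over $B$ is therefore an isomorphism on all the Chow groups considered here, and it respects virtual classes. After replacing $B$ by the torsor, we may assume that
$$\cE\subset\PP^2\times B$$
is defined by a Weierstrass cubic $F(X_0,X_1,X_2)$ whose coefficients are regular functions on $B$. The relative tangent bundle of $\pi$ is then trivial, and the hyperplane class $H$ satisfies
$$H=3\pt\,,\qquad H^2=0\qquad\text{in }\CH^*(\cE)\,.$$

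\subsection{The threefold}
Let
$$Z=\{F(X_0,X_1,X_2)=uV^3\}\ \subset\ \PP^3\times\Aff^1\times B\,,$$
where $[X_0:X_1:X_2:V]$ and $u$ are the coordinates of $\PP^3$ and $\Aff^1$. The open set $V\neq0$ is isomorphic to $\Aff^3\times B$. Along $V=0$, the partial derivatives of $F$ have no common zero. Hence, $Z\to B$ is smooth of relative dimension $3$. The fibers of $Z\to\Aff^1\times B$ are cubic surfaces, and those over $u=0$ are cones.

Let $\T=\mathbb C^*$ act with weights $0$, $1$, and $-3$ on $X_i$, $V$, and $u$. We normalize the equivariant parameter $t$ and the lift of $H$ so that the divisors $X_i=0$, $V=0$, and $u=0$ have classes $H$, $H+t$, and $-3t$. The fixed locus
$$Z^\T=\cE\sqcup\cP$$
has two components. Let $N$ be its normal bundle.
\begin{enumerate}
\item[$\bullet$] On $\cE=\{u=V=0\}$, the Chern roots of $N$ are $H+t$ and $-3t$.
\item[$\bullet$] On $\cP=\{u=X_0=X_1=X_2=0\}\cong B$, we have $H=-t$, and $N$ has three Chern roots equal to $-t$.
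\end{enumerate}
All of our formulas are homogeneous. We set $t=1$ unless $t$ is written explicitly.

The restriction of $H$ generates the subalgebra
$$A=\QQ[H]/\big(H^2(H+1)\big)=A_\cE\oplus A_\cP\ \subset\ \CH^*(Z^\T)\,,$$
where $A_\cE=\QQ\cdot1\oplus\QQ\cdot\pt$ and $A_\cP=\QQ$. The pairing
$$(\gamma,\gamma')=\int_{Z^\T/B}\frac{\gamma\gamma'}{\eu(N)}\ \in\ \QQ$$
on $A$ is nondegenerate. Let $\sD\in A\otimes A$ be the dual bivector. Its component in $A_\cE\otimes A_\cE$ is
\begin{equation}\label{bivector}
\sD_\cE=-3\,(1\otimes\pt+\pt\otimes1)-9\,\pt\otimes\pt\,.
\end{equation}

The insertions of Section \ref{insertions} extend to cycles on $\Mbar_{g,n}\times(Z^\T)^n$. To insert $\gamma\in A$, we multiply by $\gamma$ and push forward along the factor $Z^\T$. To insert $\od$, we restrict the factor to $\cE$ and apply the odd projector.

\subsection{Polynomiality}
Let $\Mbar_{g,n}(Z,m)$ be the moduli space of stable maps to the fibers of $Z\to B$ of degree $m$ with respect to $H$. Define
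$$\Omega_{g,n}=\sum_{m=0}^\infty x^m\,(\ft\times\ev)_*\frac{[\Mbar_{g,n}(Z,m)^\T]^\vir}{\eu(N^\vir)}\ \in\ \CH^*\big(\Mbar_{g,n}\times(Z^\T)^n\big)[[x]]\,.$$

\begin{prop}\label{poly}
The series $\Omega_{g,n}$ is a polynomial in $x$.
\end{prop}

\begin{proof}
The function $u$ is constant on the domain of a stable map, so there is a proper equivariant morphism
$$\epsilon:\Mbar_{g,n}(Z,m)\to\Mbar_{g,n}\times\Aff^1\times Z^n\,.$$
All markings map to a single cubic surface. The image of $\epsilon$ therefore has dimension at most
$$\dim B+(3g-3+n)+1+2n\,.$$
The relative anticanonical class of $Z$ is $H$, so the virtual dimension is $\dim B+m+n$. The equivariant Chow groups of a stack vanish above its dimension. Hence,
$$\epsilon_*[\Mbar_{g,n}(Z,m)]^\vir=0\qquad\text{for }m>3g-2+2n\,.$$
By the localization formula \cite{GP}, the restriction of the left side to the fixed locus $\Mbar_{g,n}\times\{0\}\times(Z^\T)^n$ is the coefficient of $x^m$ in $\Omega_{g,n}$ times an invertible Euler class.
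\end{proof}

\section{Genus 0 theory}

\subsection{Overview}
We calculate the genus $0$ series of $Z$ which occur in the localization formula. The outcome is an $\sR$-matrix whose entries are expressed in terms of a single hypergeometric function and its derivative.

\subsection{The mirror theorem}
By \cite{KKP}, the virtual class of $\Mbar_{0,n}(Z,m)$ pushes forward to the Euler class of the bundle with fiber $H^0(f^*\mathcal O(3))$ on $\Mbar_{0,n}(\PP^3,m)\times\Aff^1\times B$. The genus $0$ invariants of $Z$ with insertions in $A$ are therefore constants. Both the invariants and the pairing are $-\frac1{3t}$ times those of the equivariant theory of $\PP^3$ twisted by the Euler class of $\mathcal O(3)$.

Let $\langle\,\cdots\rangle$ denote the sum of the genus $0$ invariants over $m>0$ with weights $x^m$. Define an endomorphism $\sS(z)$ of $A$ and a bivector $\sW(z,w)$ by
\begin{eqnarray*}
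(\sS(z)\gamma,\gamma')&=&(\gamma,\gamma')+\Big\langle\frac{\gamma'}{z-\psi},\gamma\Big\rangle\,,\\
(\sW(z,w),\gamma\otimes\gamma')&=&\Big\langle\frac{\gamma}{z-\psi},\frac{\gamma'}{w-\psi}\Big\rangle\,.
\end{eqnarray*}
By localization, the coefficient of $x^m$ in $\sS$ is rational in $z$. The coefficient in $\sW$ is a finite sum of products of a rational function of $z$ and a rational function of $w$. Unless stated otherwise, we expand these functions as Laurent series at $0$.

Let $D=x\frac{d}{dx}$ and $\theta=H+zD$, and let $\star$ be the small quantum product. We will use two standard identities \cite{G96,G98}:
\begin{equation}\label{standard}
\theta\,\sS(z)\gamma=\sS(z)(H\star\gamma)\,,\qquad\sW(z,w)=\frac{\big(\sS(z)\otimes\sS(w)\big)\sD-\sD}{z+w}\,.
\end{equation}
By the second, the inverse of $\sS(z)$ is the adjoint of $\sS(-z)$. The mirror theorem for hypersurfaces of index $1$ \cite{G96}, see also \cite{P}, takes the following form here.

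\vspace{8pt}
\noindent{\bf Theorem B} (Givental). {\em We have $\sS(z)1=e^{-6x/z}\,I$ modulo $H^2(H+t)$, where
$$I=\sum_{m=0}^\infty x^m\,\frac{\prod_{k=1}^{3m}(3H+kz)}{\prod_{k=1}^m(H+kz)^3(H+t+kz)}\,.$$}

\subsection{The $\sR$-matrix}
Let $\eta$ be a variable satisfying $\eta^2=0$. Define $a\in1+x\QQ[[x]]$ and $\sigma\in x\QQ[[x]]$ by
$$Y=\sum_{m=0}^\infty x^m\,\frac{\prod_{k=1}^{3m}(3\eta+k)}{\prod_{k=1}^m(\eta+k)^3}=a\,e^{\sigma\eta}\,,$$
so $a=1+6x+90x^2+\ldots$ and $\sigma=15x+\ldots\,$. Let
$$b=Da\,,\qquad K=1-27x\,,\qquad Q=xe^\sigma\,,\qquad q=Q^3\,.$$
With $\nabla=D+\eta$, the recursion for the coefficients of $Y$ is
\begin{equation}\label{pf}
K\,\nabla^2Y=27x\,\nabla Y+6x\,Y\,.
\end{equation}
Equivalently, $a$ and $a\log Q$ are annihilated by $KD^2-27xD-6x$. Their Wronskian is
\begin{equation}\label{wronskian}
a^2(1+D\sigma)=K^{-1}\,.
\end{equation}

Two subrings of $\QQ[[x]]$ will be important:
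$$\Lambda_0=\QQ[x,K^{-1}]\ \subset\ \Lambda=\Lambda_0[a,a^{-1},b]\,.$$
Using the decomposition $A=A_\cE\oplus A_\cP$, we define
$$\mathsf s=(\sigma H-6x\,,\ 21x)\,,\qquad\sR(z)=e^{-\mathsf s/z}\,\sS(z)\,.$$

\begin{prop}\label{rmatrix}
There is a series $\mathsf G\in1+H\,\QQ[[z]]$ with the following property. For every $\gamma\in A$, there exist $\alpha,\beta,\varphi\in\Lambda_0[[z]]$ for which
$$\sR(z)\gamma=\left(\mathsf G\cdot\Big(\alpha\,a+\beta\,\Big(zb+\frac{H}{Ka}\Big)\Big)\,,\ \varphi\right).$$
For $\gamma=1$, we have $\alpha=1+O(z)$ and $\varphi=K^{-1}+O(z)$.
\end{prop}

The matrix entries of $\sR(z)$ therefore lie in $\Lambda[[z]]$. The same is true of the inverse of $\sR(z)$, which is the adjoint of $\sR(-z)$. We extend $\sR$ to the odd insertion by
$$\sR(z)\od=\od\,.$$

\subsection{Proof of Proposition \ref{rmatrix}}
We first express $\sS$ in terms of $I$. By \eqref{standard},
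$$\sS(z)H=\theta\,\sS(z)1\,,\qquad\sS(z)(H\star H)=\theta^2\,\sS(z)1\,.$$
Hence, $H\star H$ is the constant term of $\theta^2(e^{-6x/z}I)$ at $z=\infty$. After $t$ is restored, the constant term is a homogeneous quadratic polynomial in $H,t,x$ which equals $H^2$ at $x=0$. So $1$, $H$, and $H\star H$ form a basis of $A[x]$ over $\QQ[x]$. Since $\theta\circ e^{-6x/z}=e^{-6x/z}\circ(\theta-6x)$, every $\gamma\in A$ satisfies
\begin{equation}\label{operator}
\sS(z)\gamma=e^{-6x/z}\,(c_0+c_1\theta+c_2\theta^2)\,I
\end{equation}
for some $c_i\in\QQ[x,z]$. For $\gamma=1$, the operator in parentheses is $1$. We treat the two components separately.

\vspace{8pt}
\noindent$\bullet$ On $\cE$, let $\eta=H/z$, so $\theta=z\nabla$. Let $P_k(s)$ be the polynomial with values $1^k+\ldots+s^k$, and define
$$G(s)=\exp\left(\sum_{k=1}^\infty\frac{(-z)^k}{k}P_k(s)\right)\ \in\ 1+z\,\QQ[s][[z]]\,.$$
Since $G(s)=G(s-1)/(1+zs)$, we have
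$$\prod_{k=1}^m\frac1{H+1+kz}=\frac{G(m+\eta)}{G(\eta)}\,,\qquad I|_\cE=G(\eta)^{-1}\,G(\nabla)\,Y\,.$$
Let $\mathsf G=G(\eta)^{-1}=1-\eta\,G'(0)$. Because $G'(0)$ is divisible by $z$, the series $\mathsf G$ lies in $1+H\QQ[[z]]$.

By \eqref{pf}, all $\nabla^kY$ lie in $\Lambda_0Y+\Lambda_0\nabla Y$. The $z^0$ coefficient of the operator $(c_0+c_1z\nabla+c_2z^2\nabla^2)\,G(\nabla)$ does not involve $\nabla$. We conclude
$$(c_0+c_1\theta+c_2\theta^2)\,I|_\cE=\mathsf G\cdot(\alpha\,Y+\beta\,z\nabla Y)\,,\qquad\alpha,\beta\in\Lambda_0[[z]]\,,$$
with $\alpha=c_0$ modulo $z$. By \eqref{wronskian},
$$Y=e^{\sigma H/z}\,a\,,\qquad z\nabla Y=e^{\sigma H/z}\Big(zb+\frac{H}{Ka}\Big)\,.$$
The claim for the first component follows from \eqref{operator}.

\vspace{8pt}
\noindent$\bullet$ On $\cP$, we have $\theta=-1+zD$. We require an asymptotic expansion of the type studied by Zagier and Zinger \cite{ZZ}. The series $I|_\cP$ is the unique solution in $1+x\,\QQ((z))[[x]]$ of
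$$\theta^2(\theta+1)\,I=3x\,(3\theta+z)(3\theta+2z)\,I\,.$$
Substitute $I=e^{27x/z}\phi$. The operator $\theta$ becomes $\vartheta=-K+zD$. Using
$$\vartheta+1=x\Big(27+z\frac{d}{dx}\Big)\,,\qquad\vartheta\circ x=x\circ(\vartheta+z)\,,$$
the equation becomes
\begin{equation}\label{pointode}
(\vartheta+z)^2\,\frac{d\phi}{dx}+(27\vartheta+21z)\,\phi=0\,.
\end{equation}

Let $U=K^{-1}\QQ[K^{-1}]$. We construct a solution $\phi=\sum_{k\geq0}\phi_kz^k$ of \eqref{pointode} with $\phi_k\in U$ and $\phi|_{x=0}=1$. The operator $\frac{d}{dx}$ maps $U$ to $K^{-1}U$, and $D$ preserves both $U$ and $K^{-1}U$. The coefficient of $z^k$ in \eqref{pointode} therefore has the form
$$K\,\frac{d}{dx}(K\phi_k)=h_k\,,$$
where $h_0=0$ and $h_k\in U$ is determined by $\phi_{k-1}$ and $\phi_{k-2}$. Take $\phi_0=K^{-1}$. For $k>0$, the function $h_k/K\in K^{-2}\QQ[K^{-1}]$ has a primitive in $\QQ[K^{-1}]$ which vanishes at $x=0$. Dividing the primitive by $K$ gives $\phi_k\in U$.

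By uniqueness, $I|_\cP=e^{27x/z}\phi$. The second component of $\sR(z)\gamma$ is then
$$\varphi=(c_0+c_1\vartheta+c_2\vartheta^2)\,\phi\ \in\ \Lambda_0[[z]]\,,$$
which completes the proof. \qed

\section{Quasimodularity}

\subsection{Overview}
We write $\Omega_{g,n}$ as a sum over stable graphs in which $\sC_{g,n}$ appears as the leading term of a vertex. Theorems \ref{main} and \ref{hae} are then deduced from Proposition \ref{poly}. The graph sum is proven in Section \ref{graphproof}.

\subsection{The graph sum}
The fixed locus $Z^\T$ has twisted Gromov-Witten cycles
$$\Phi_{g,n}(Q)=\sum_{m=0}^\infty Q^m\,(\ft\times\ev)_*\frac{[\Mbar_{g,n}(Z^\T,m)]^\vir}{\eu\big(H^0(f^*N)-H^1(f^*N)\big)}\,.$$
Here, $m$ is again the degree with respect to $H$. A degree $d$ map to a fiber of $\cE$ has weight $Q^{3d}=q^d$.

An insertion which depends on $z$ is always evaluated at the cotangent class of its marking. The fibers of $Z^\T\to B$ contain no rational curves, so the domains of stable maps to $Z^\T$ are stable, and their cotangent classes are pulled back from $\Mbar_{g,n}$.

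Define the tail and edge terms by
$$\mathsf t(z)=z\big(1-\sR(-z)1\big)\,,\qquad\sV(z,w)=\frac{\sD-\big(\sR(-z)\otimes\sR(-w)\big)\sD}{z+w}\,.$$
The numerator of $\sV$ vanishes for $w=-z$, so $\sV$ is a power series in $z$ and $w$ with coefficients in $A\otimes A\otimes\Lambda$. The vertex term is
$$\Theta_{g,n}=\sum_{k=0}^\infty\frac1{k!}\,p_{k*}\,\Phi_{g,n+k}(Q)\big(\,\cdot\,,\ldots,\,\cdot\,,\underbrace{\mathsf t,\ldots,\mathsf t}_k\big)\,,$$
where $p_k$ forgets the last $k$ markings and $Q=xe^\sigma$. The sum converges $x$-adically since $\mathsf t$ vanishes at $x=0$.

\begin{prop}\label{graph}
For insertions $\gamma_i\in A\cup\{\od\}$, we have
$$\Omega_{g,n}(\gamma_1,\ldots,\gamma_n)=\sum_\Gamma\frac1{|\Aut(\Gamma)|}\,\xi_{\Gamma*}\prod_v\Theta_{g(v),n(v)}\,,$$
where $\sR(-z)\gamma_i$ is inserted at the leg $i$ and $\sV(z,w)$ is inserted at every edge. The sum is over stable graphs of genus $g$ with $n$ legs, and $\xi_\Gamma$ is the gluing morphism.
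\end{prop}

The two components of $Z^\T$ give a decomposition $\Theta_{g,n}=\Theta^\cE_{g,n}+\Theta^\cP_{g,n}$.

\begin{lem}\label{vertex}
The series $\Theta^\cP_{g,n}$ lies in $\CH^*\otimes\Lambda_0$. On $\Mbar_{g,n}\times\cE^n$, we have
$$\Theta^\cE_{g,n}=(-3)^{g-1}a^{-(2g-2+n)}\,\sC_{g,n}+\ldots\,,$$
where the dots stand for terms of codimension greater than $g-1+n$.
\end{lem}

\begin{proof}
Let $c=a$ on $\cE$, and let $c=K^{-1}$ on $\cP$. By Proposition \ref{rmatrix},
$$\mathsf t(z)=(1-c)z+\mathsf t'(z)\,,$$
where $\mathsf t'$ lies in the ideal $(z^2,zH)$ on $\cE$ and in $z^2\Lambda_0[[z]]$ on $\cP$. We sum over the insertions of $(1-c)z$ by the dilaton equation. On each component, the result is
$$\sum_{k=0}^\infty\frac{c^{-(2g-2+n+k)}}{k!}\,p_{k*}\,\Phi_{g,n+k}(Q)\big(\,\cdot\,,\ldots,\,\cdot\,,\mathsf t',\ldots,\mathsf t'\big)\,.$$
Every insertion of $\mathsf t'$ raises the codimension of the push-forward by at least $1$, so the sum is finite. On $\cP$, the cycles $\Phi$ do not depend on $Q$, and the first claim follows.

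On $\cE$, the part of lowest codimension comes from $k=0$. The summands of $N$ have weights $1$ and $-3$, and the second has Euler characteristic $1-g$ on the domain. The inverse Euler class in $\Phi_{g,n}$ therefore has constant term $(-3)^{g-1}$.
\end{proof}

The connection between $\Lambda$ and modular forms is given by the following result, proven in Appendix \ref{appendix}.

\begin{prop}\label{modular}
The series $x,a,b$ are algebraically independent, and
$$E_2=(1-36x)a^2+4Kab\,,\quad E_4=(1-24x)a^4\,,\quad E_6=(1-36x+216x^2)a^6\,.$$
Inside $\QQ[[x]]=\QQ[[Q]]$, we have $\Lambda\cap\QQ[[q]]=\QMod$.
\end{prop}

\subsection{Proof of Theorem \ref{main}: quasimodularity}\label{qmodproof}
We prove
\begin{equation}\label{inring}
\Theta_{g,n}\in\CH^*\otimes\Lambda
\end{equation}
by induction on $3g-3+n$. By Proposition \ref{poly}, the left side of Proposition \ref{graph} lies in $\CH^*\otimes\QQ[x]$. The contribution of every graph with at least one edge lies in $\CH^*\otimes\Lambda$ by Proposition \ref{rmatrix} and the induction hypothesis. Hence, so does the contribution
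$$\Theta_{g,n}\big(\sR(-\psi_1)\gamma_1,\ldots,\sR(-\psi_n)\gamma_n\big)$$
of the graph with no edges. The entries of $\sR^{-1}$ lie in $\Lambda[[z]]$, and the classes $\psi_i$ are nilpotent. Therefore, $\Theta_{g,n}(\gamma_1,\ldots,\gamma_n)\in\CH^*\otimes\Lambda$ for all insertions. We recover \eqref{inring} as in \eqref{recover}.

By Lemma \ref{vertex}, $\Theta^\cE_{g,n}$ lies in $\CH^*\otimes\Lambda$. After taking the part of codimension $g-1+n$, we obtain
$$\sC_{g,n}=\sum_{i=1}^s\zeta_i\otimes f_i\,,\qquad f_i\in\Lambda\,,$$
where the cycles $\zeta_i$ may be chosen linearly independent. Since $\sC_{g,n}$ is a series in $q=Q^3$, so is each $f_i$. By Proposition \ref{modular}, $f_i\in\QMod$. The weights will be determined together with Theorem \ref{hae}. \qed

\subsection{Proof of Theorem \ref{hae} and of the weight formula}
Let $\partial$ be a derivation of $\Lambda$ which vanishes on $\Lambda_0$. Define
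$$\kappa=\frac{\partial a}{a}\,,\qquad\nu=Ka^2\,\partial\Big(\frac ba\Big)\,.$$
Let $r_0(z)$ be the $\Lambda[[z]]$-linear endomorphism of $A_\cE\otimes\Lambda[[z]]$ given by
$$r_0(z)1=\kappa\,,\qquad r_0(z)H=-\kappa H+\nu z\,.$$
On the two vectors $a$ and $zb+\frac{H}{Ka}$, the actions of $\partial$ and $r_0$ agree. By Proposition \ref{rmatrix},
$$\partial\sR(z)=r(z)\,\sR(z)\,,$$
where $r=\mathsf G\,r_0\,\mathsf G^{-1}$ on $A_\cE$ and $r=0$ on $A_\cP$ and on $\od$.

Write $r_{12}=r(-z)\otimes1+1\otimes r(-w)$. The derivative of the edge term is
$$\partial\sV=r_{12}\sV-\delta\,,\qquad\delta(z,w)=\frac{r_{12}\,\sD_\cE}{z+w}\,.$$
The first equation shows that $\delta$ is a power series. Define
\begin{eqnarray*}
\Xi_{g,n}(\gamma)&=&\partial\Theta_{g,n}(\gamma)+\sum_{i=1}^n\Theta_{g,n}(\gamma_1,\ldots,r(-\psi_i)\gamma_i,\ldots,\gamma_n)\\
&&-\sum_{\Gamma\text{ with one edge}}\frac1{|\Aut(\Gamma)|}\,\xi_{\Gamma*}\Big(\prod_v\Theta_{g(v),n(v)}\Big)(\gamma,\delta)\,,
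\end{eqnarray*}
where $\delta$ is inserted at the edge in the last sum.

Apply $\partial$ to Proposition \ref{graph}. The left side becomes $0$ by Proposition \ref{poly}. On the right side, $\partial$ acts on a vertex, a leg, or an edge. We assign every factor $r(-\psi)$ to the adjacent vertex. If an edge receives $-\delta$, we contract the edge and assign the term to the resulting vertex. The derivative is then the graph sum of Proposition \ref{graph} with one distinguished vertex, which carries $\Xi$ instead of $\Theta$. The induction of Section \ref{qmodproof} yields
\begin{equation}\label{xi}
\Xi_{g,n}=0\,.
\end{equation}

We now take insertions $\gamma_i\in\{1,\od,\pt\}$ on the component $\cE$ and extract the leading term of \eqref{xi}, which has codimension $g-1+|\{i:\gamma_i\neq1\}|$. By Lemma \ref{vertex}, $\partial\Theta^\cP=0$, so $\cP$ does not contribute even when $n=0$. Give $z$, $w$, and $H$ degree $1$. The operator $r_0$ preserves degree, and $r-r_0$ raises degree. Since $H=3\pt$, we have
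$$r_0(-z)1=\kappa\,,\qquad r_0(-z)\pt=-\kappa\,\pt-\frac\nu3z\,.$$
By \eqref{bivector}, the part of $\delta$ of degree $0$ is $\nu\,(1\otimes1)$. For a graph with one edge, the product of the scalar factors of Lemma \ref{vertex} is $(-3)^{g-2}a^{-(2g-2+n)}$. After division by $(-3)^{g-1}a^{-(2g-2+n)}$, the leading term of \eqref{xi} is
\begin{eqnarray}
\partial\sC_{g,n}(\gamma)&=&\kappa\Big(2g-2+\sum_{i=1}^n\wt(\gamma_i)\Big)\sC_{g,n}(\gamma)\nonumber\\
&&+\ \frac\nu3\sum_{\gamma_i=\pt}\psi_i\cdot\sC_{g,n}(\gamma_1,\ldots,\gamma_{i-1},1,\gamma_{i+1},\ldots,\gamma_n)\label{master}\\
&&-\ \frac\nu3\sum_{\Gamma\text{ with one edge}}\frac1{|\Aut(\Gamma)|}\,\xi_{\Gamma*}\Big(\prod_v\sC_{g(v),n(v)}\Big)(\gamma,1,1)\,.\nonumber
\end{eqnarray}

By Proposition \ref{modular}, we may prescribe $\partial a$ and $\partial b$ freely.

\vspace{8pt}
\noindent$\bullet$ Let $\partial a=a$ and $\partial b=b$. Then $\kappa=1$, $\nu=0$, and $\partial E_k=kE_k$ for $k=2,4,6$. Equation \eqref{master} is the weight formula of Theorem \ref{main}.

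\vspace{8pt}
\noindent$\bullet$ Let $\partial a=0$ and $\partial b=-\frac{6}{Ka}$. Then $\kappa=0$, $\nu=-6$, and
$$\partial C_2=1\,,\qquad\partial E_4=\partial E_6=0\,.$$
Twice the sum over graphs in \eqref{master} equals the sum of the $\iota_*$ and $j_*$ terms of Theorem \ref{hae}. Equation \eqref{master} is therefore the holomorphic anomaly equation. \qed

\subsection{Proof of Proposition \ref{graph}}\label{graphproof}
We follow Givental's resummation \cite{G01}, see also \cite{CGL}, and check that each step is valid for Chow classes.

\subsubsection{Fixed maps}
A $\T$-fixed stable map has image in a cone over $u=0$. The invariant curves of the cone are the elliptic curve and the lines through the vertex. The fixed loci are indexed by the usual graphs \cite{GP}:
\begin{enumerate}
\item[$\bullet$] A vertex is a connected component of the inverse image of $Z^\T$. It is either a point or the domain of a stable map to $Z^\T$.
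\item[$\bullet$] An edge is a cover of a line, totally ramified over the two fixed points. Every edge joins a vertex over $\cE$ to a vertex over $\cP$.
\end{enumerate}
A line has tangent weights $1$ at $\cE$ and $-1$ at $\cP$. The smoothing parameter of every node which lies on an edge therefore has nonzero weight. The normal bundle of a line is a sum of line bundles with weights $(0,-1)$ and $(-3,-1)$ at the two ends, so an edge has no fixed obstructions. The edges of degree $k$ are parameterized by a $\mu_k$-gerbe over $\cE$.

Suppose we cut the domain at a node between a vertex curve and an edge. By the normalization sequence, the localization contribution is the product over $Z^\T$ of the contributions of the pieces, multiplied by
\begin{equation}\label{node}
\frac{\eu(N)}{-\psi-\psi'}\,,
\end{equation}
where $\psi$ and $\psi'$ are the equivariant cotangent classes of the two branches.

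\subsubsection{Rational trees}
The following property of $Z$ replaces the K\"unneth formula.

\begin{lem}\label{ambient}
Let $M$ be a component of the fixed locus of $\Mbar_{0,n}(Z,m)$ on which no two markings lie on the same vertex. Then,
$$\ev_*\left(\frac{\prod_i\psi_i^{k_i}}{\eu(N^\vir)}\cap[M]^\vir\right)\ \in\ A^{\otimes n}\ \subset\ \CH^*\big((Z^\T)^n\big)\,.$$
\end{lem}

\begin{proof}
In genus $0$, all vertex curves are contracted. Edges which meet at $\cP$ impose no condition on each other. Up to gerbes and a finite quotient, $M$ is therefore a product of spaces $\Mbar_{0,k}$ and a fiber power of $\cE$, with one factor $\cE$ for each vertex over $\cE$. The virtual class is the fundamental class.

In equivariant $K$-theory, the relative tangent bundle of $Z$ is a combination of the line bundles $\mathcal O$, $\mathcal O(1)$, and $\mathcal O(3)$ twisted by characters. The edge factors and the cotangent classes of the edges are hence polynomials in the class $H$ of the adjacent vertex over $\cE$. The integrand is a polynomial with rational coefficients in these classes $H$ and in classes from the spaces $\Mbar_{0,k}$. The markings lie on distinct factors, and the remaining factors $\cE$ are integrated out by $\pi_*1=0$ and $\pi_*H=3$.
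\end{proof}

Stabilization of the domain contracts all edges and some of the vertices of genus $0$. The surviving vertices form a stable graph $\Gamma$. The rest of the domain consists of rational trees of positive degree, which are of three types:
\begin{enumerate}
\item[(i)] tails, with one point of attachment and no marking,
\item[(ii)] legs, with one point of attachment and one marking,
\item[(iii)] bridges, with two points of attachment and no marking.
\end{enumerate}
The bridges correspond to the edges of $\Gamma$. Each tree lies in a fixed locus of $\Mbar_{0,1}(Z,m)$ or $\Mbar_{0,2}(Z,m)$ for which every point of attachment is an otherwise free endpoint of an edge. Lemma \ref{ambient} applies to these loci. Their contributions are therefore determined by pairing with $A$, and a leg contributes $0$ when $\od$ is inserted at its marking.

Consider the localization formula for a genus $0$ invariant with the insertion $\frac1{-z-\psi}$. If the marking lies on a contracted component, $\psi$ is nilpotent and only negative powers of $z$ occur. If the marking is an endpoint of an edge, $\psi$ is invertible and only nonnegative powers occur. Let $[\ \cdot\ ]_+$ denote the part of a Laurent series with nonnegative exponents in all variables. After including the factors \eqref{node}, the sums over the three types of trees are
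$$\varepsilon(z)=\big[z(1-\sS(-z)1)\big]_+\,,\qquad\big[\sS(-z)\gamma\big]_+\,,\qquad\big[\sW(-z,-w)\big]_+\,.$$
The first formula uses the string equation. The second includes the term $\gamma$ of a marking which lies directly on a surviving vertex. For $\gamma=\od$, only that term is present.

We conclude that $\Omega_{g,n}(\gamma_1,\ldots,\gamma_n)$ is a sum over stable graphs with the above leg and bridge insertions and with vertex terms
\begin{equation}\label{rawvertex}
\sum_{k=0}^\infty\frac1{k!}\,p_{k*}\,\Phi_{g(v),n(v)+k}(x)\big(\,\cdot\,,\ldots,\,\cdot\,,\varepsilon,\ldots,\varepsilon\big)\,.
\end{equation}
At this stage, all insertions are evaluated at the cotangent classes of $\Mbar_{g(v),n(v)+k}$.

\subsubsection{The shift}
The twisted virtual classes of $Z^\T$ are compatible with pull-back along the morphism which forgets a marking. The string and divisor equations therefore hold for the cycles $\Phi$. For insertions $f_i(z)$, repeated application gives
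\begin{multline}\label{shift}
\sum_{k=0}^\infty\frac1{k!}\,p_{k*}\,\Phi_{g,l+k}(x)\big(f_1,\ldots,f_l,\mathsf s,\ldots,\mathsf s\big)\\
=\Phi_{g,l}(xe^\sigma)\big([e^{\mathsf s/z}f_1]_+,\ldots,[e^{\mathsf s/z}f_l]_+\big)\,.
\end{multline}
An insertion $\od$ carries no cotangent class and is unchanged.

Write $\varepsilon=\mathsf s+(\varepsilon-\mathsf s)$ in \eqref{rawvertex} and apply \eqref{shift}. The degree variable becomes $Q$. Since $[e^{\mathsf s/z}[f]_+]_+=[e^{\mathsf s/z}f]_+$ and since $\sR(-z)=e^{\mathsf s/z}\sS(-z)$ is a power series in $z$, the three types of insertions transform as follows.

\vspace{8pt}
\noindent$\bullet$ A tail becomes
$$\big[e^{\mathsf s/z}(\varepsilon-\mathsf s)\big]_+=\big(z+\mathsf s-z\,\sR(-z)1\big)-\mathsf s=\mathsf t(z)\,.$$

\noindent$\bullet$ A leg becomes $\sR(-z)\gamma$.

\vspace{8pt}
\noindent$\bullet$ Multiplication by $\mathsf s$ is self-adjoint, so $(\mathsf s\otimes1)\sD=(1\otimes\mathsf s)\sD$. By \eqref{standard},
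$$\big(e^{\mathsf s/z}\otimes e^{\mathsf s/w}\big)\,\sW(-z,-w)=\sV(z,w)+\sum_{k=1}^\infty\frac{(z+w)^{k-1}}{k!\,z^kw^k}\,(\mathsf s^k\otimes1)\sD\,.$$
The last sum has only negative exponents. A bridge therefore becomes $\sV(z,w)$.

\vspace{8pt}
It remains to compare the cotangent class at a half-edge of $\Gamma$ with its pull-back from $\Mbar_{g(v),n(v)}$. The difference is a sum of boundary divisors on which the half-edge lies on a rational component together with $l\geq1$ of the forgotten markings. The moduli space of the component has dimension $l-1$, while the $l$ insertions of $\mathsf t$ are each divisible by a cotangent class. The difference does not contribute, and the vertex term is $\Theta_{g(v),n(v)}$. \qed

\section{Hurwitz cycles}

\subsection{Overview}
Let $g\geq 2$ and $n=2g-2$, and let $[y]\in\CH_0(E^n)$ be the class of the $n$ distinct branch points. The Gromov-Witten/Hurwitz correspondence of \cite{OkP1} for simple branching has the following lift to Chow.

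\begin{prop}\label{gwh}
We have
$$\sum_{d=1}^\infty\mathsf{Hur}_{g,d}(y)\,q^d=\psi_1\cdots\psi_n\cdot\sC_g([y])\,.$$
\end{prop}

\subsection{Proof of Theorem \ref{hur}}
Quasimodularity follows from Proposition \ref{gwh} and Theorem \ref{main}. The terms of \eqref{recover} with some $\gamma_i=1$ are annihilated by $[y]$. The remaining terms have weights between $2g-2+n=4g-4$ and $2g-2+2n=6g-6$. \qed

\subsection{Proof of Proposition \ref{gwh}}
Since the $y_i$ are distinct, there is no degree $0$ term. Let $d>0$. Blow up $E\times\Aff^1$ at the points $(y_i,0)$. The special fiber is $E$ with a rational curve $L_i$ attached at each $y_i$, and the $i^{th}$ point condition specializes to $L_i$. Because the base of the degeneration is $\Aff^1$, the cycle form of the degeneration formula \cite{Li} calculates $\psi_1\cdots\psi_n\cdot\sC_g([y])$ in $\CH_0(\Mbar_{g,n})$.

Every term of the formula is the image of a product of cycles on moduli spaces of relative maps to $E$ and to the $L_i$. In a nonzero term, each factor has dimension $0$. Consider the connected components of the domain over $L_i$, with genera $h$ and contact partitions $\mu$. All have positive degree. The dimension condition is
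$$\sum\big(2h-2+|\mu|+\ell(\mu)\big)=1\,.$$
The summands are nonnegative. Hence, one component has $h=0$ and $\mu=(2)$, and all others have $h=0$ and $\mu=(1)$.

These components are contracted by stabilization, so only the degree of the cycle associated to $L_i$ matters. By \cite{OkP1}, the degree vanishes unless the marking lies on the component with $\mu=(2)$. That component contributes $\frac12$, which cancels the gluing multiplicity $2$.

The remaining factor is the moduli space of connected genus $g$ maps to $E$ relative to the $y_i$, with profile $(2,1^{d-2})$ at each point. There are no further branch points, so the space consists of the Hurwitz covers, each counted with weight $1/|\Aut(f)|$. Stabilization moves the $i^{th}$ marking to the ramification point over $y_i$. The total is $\mathsf{Hur}_{g,d}(y)$. \qed

\appendix

\section{On modular forms of level 3}\label{appendix}

We prove Proposition \ref{modular}. Let $Q=e^{2\pi i\tau/3}$, so $q=e^{2\pi i\tau}$. Let $\Gamma^0(3)\subset\SL$ be the subgroup of matrices with upper right entry divisible by $3$. We use the following classical facts about the hypergeometric series $a={}_2F_1(\frac13,\frac23;1;27x)$, see \cite{BBG,BB}.
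\begin{enumerate}
\item[$\bullet$] We have $a=\sum_{k,l\in\mathbb Z}Q^{k^2+kl+l^2}$. As a function of $\tau$, the series $a$ is a holomorphic modular form of weight $1$ for $\Gamma^0(3)$. Its character is the Legendre symbol modulo $3$ of the lower right entry.
\item[$\bullet$] The function $x$ generates the field of modular functions for $\Gamma^0(3)$.
\item[$\bullet$] We have $E_4(q)=(1-24x)a^4$ and $E_6(q)=(1-36x+216x^2)a^6$.
\end{enumerate}
The discriminant and the $j$-invariant are then
\begin{equation}\label{disc}
\Delta=\frac{E_4^3-E_6^2}{1728}=x^3Ka^{12}\,,\qquad j=\frac{(1-24x)^3}{x^3K}\,.
\end{equation}
By \eqref{wronskian}, $q\frac{d}{dq}=\frac13Ka^2D$. Therefore,
$$E_2=q\frac{d}{dq}\log\Delta=(1-36x)a^2+4Kab\,.$$
Since $E_2,E_4,E_6$ are algebraically independent, so are $x,a,b$. We also see that $\QMod\subset\Lambda$ and $\Lambda=\Lambda_0[a,a^{-1},E_2]$.

Let $f\in\Lambda\cap\QQ[[q]]$, and write
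$$f=\sum_{k,l}f_{k,l}\,E_2^{\,l}\,,\qquad f_{k,l}\in a^k\Lambda_0\,.$$
Each $f_{k,l}$ is a meromorphic modular form of weight $k$ for the normal subgroup $\Gamma(3)\subset\SL$, and so is its translate $f_{k,l}(\tau+1)$. An expression of a function as a polynomial in $E_2$ with such coefficients is unique \cite{KZ}. Since $f$ and $E_2$ are invariant under $\tau\mapsto\tau+1$, every $f_{k,l}$ is invariant. Hence, $f_{k,l}$ transforms with weight $k$ under both
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix}\in\Gamma^0(3)\,,$$
which together generate $\SL$.

Because $\Delta$ has no zeros, \eqref{disc} shows that $a$ and $K$ are nonzero at every point of the upper half plane where $x$ is finite. The poles of $f_{k,l}$ therefore lie in the locus $x=\infty$, where $j=0$. The zeros of $j$ form a single $\SL$-orbit, and the orbit also contains points with $x=\frac1{24}$. Since the set of poles is $\SL$-invariant, it is empty. Finally, $f_{k,l}\in\QQ[[Q]]$ is holomorphic at the cusp and has rational coefficients. We conclude that $f_{k,l}\in\QQ[E_4,E_6]$ and $f\in\QMod$. \qed

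\end{document}
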